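\documentclass[12pt]{article}
\usepackage{a4,times,amsmath,amssymb,amsthm}
\newtheorem{thm}{\sc Theorem}
\newtheorem{lemma}[thm]{\sc Lemma}
\newtheorem{prop}[thm]{\sc Proposition}
\newtheorem{cor}[thm]{\sc Corollary}
\newtheorem{rmk}[thm]{\sc Remark}
\newcommand{\A}{\mathbb{A}}\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}\newcommand{\GL}{{\rm GL}}
\newcommand{\cA}{\mathcal{A}}\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}\newcommand{\bs}{\backslash}
\newcommand{\re}{\operatorname{Re}}\newcommand{\im}{\operatorname{Im}}
\newcommand{\cov}{\operatorname{covol}}\newcommand{\hgt}{\operatorname{ht}}

\begin{document}

\begin{center}
{\LARGE Critical zeros and random matrix statistics for Rankin-Selberg $L$-functions of large degree}
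\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent Fix distinct cusp forms $\pi_1,\dots,\pi_r$ on general linear groups over $\Q$, and let $\sigma$ vary in a harmonically weighted family of cusp forms on $\GL_m$, with $m\to\infty$. We prove unconditionally that the functions $L(s,\sigma\times\pi_i)$, rescaled about the central point, converge in law to independent copies of the limiting characteristic polynomial of a random unitary matrix. As an application, almost all central values are non-zero, and almost all zeros of bounded height are simple, lie on the critical line, and belong to only one of the $r$ functions.
\end{abstract}

\bigskip

Let $\A$ denote the adeles of $\Q$, and let $\sigma$ and $\pi$ be unitary cuspidal representations of $\GL_m(\A)$ and $\GL_n(\A)$. Three things are expected of the zeros of a typical $L(s,\sigma\times\pi)$. They should lie on the critical line. They should be spaced like the eigenvalues of a random unitary matrix. And a different $\pi$ should produce an independent set of zeros, which is a statistical form of multiplicity one. The zero-free regions known for an arbitrary pair stay close to the edge of the critical strip. Brumley [Br1] found one whose width is an inverse power of the conductors. When one factor is fixed, Thorner [T] has recently shown that the power can be taken arbitrarily small.

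More can be said on average. Montgomery [Mo], Rudnick and Sarnak [R-S], and Iwaniec, Luo and Sarnak [I-L-S] confirmed the random matrix predictions for test functions of restricted Fourier support. In some large families the support has been pushed to $(-4,4)$ under GRH [C-L], [B-C-L]. Katz and Sarnak [K-S] obtained unrestricted results for function fields, by letting the field of constants grow. As for the critical line, more than two thirds of the zeros of $\zeta(s)$ are simple and lie on it [A-F]; for twists of $L$-functions of degrees two and three see [C-K-L-T]. Over number fields these methods share one limitation: they evaluate the mean square of a Dirichlet polynomial only when its length is at most a certain power of the conductor.

This paper removes that limitation, for the polynomials that govern the zeros, by letting the degree $m$ grow. The results of Brumley and Thorner at the edge of the strip then imply all three expectations in statistical form. Neither GRH nor the Ramanujan conjecture is assumed.

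Throughout, $m\to\infty$, and $q=q(m)$ is any prime with
\[
\log q\asymp m\log m .
\]
We take any non-trivial even character $\omega$ modulo $q$. The family $\cF_m$ consists of the cuspidal representations of $\GL_m(\A)$ with central character $\omega$ and conductor $2^{m+1}q$ which are spherical at infinity and simple supercuspidal at $2$. It carries the harmonic weights of the Kuznetsov formula, for a test function specified in Section \ref{prelim}, and these make it a probability space. We fix pairwise non-isomorphic unitary cuspidal representations $\pi_i$ of $\GL_{n_i}(\A)$, $1\le i\le r$. Their central characters are not normalized, so twists by $|\det|^{it}$ are allowed.

Let $U$ be Haar distributed in ${\rm U}(N)$. Chhaibi, Najnudel and Nikeghbali [C-N-N] showed that $\det(1-e^{-z/N}U)/\det(1-U)$ converges in law, for the topology of locally uniform convergence, to a random entire function $\xi(z)$. Its zeros are simple, and are $2\pi i$ times the points of the sine process.

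\medskip
\noindent{\sc Theorem \ref{main}.} {\it Let $\sigma$ be drawn from $\cF_m$. With probability tending to $1$, none of the values $L(\frac12,\sigma\times\pi_i)$ vanishes. The entire functions
\[
z\longmapsto L\Big(\frac12+\frac{z}{n_i\log q},\sigma\times\pi_i\Big)\Big/L\Big(\frac12,\sigma\times\pi_i\Big),\qquad 1\le i\le r,
\]
converge jointly in law to $r$ independent copies of $\xi$.}
\medskip

In particular the low-lying zeros converge to independent sine processes, with no restriction on Fourier support.

\medskip
\noindent{\sc Corollary \ref{critical}.} {\it Fix $T>0$. With probability tending to $1$, each $L(s,\sigma\times\pi_i)$ has $(1+o(1))Tn_i\log q/\pi$ non-trivial zeros with $|\im s|\le T$. All but $o(\log q)$ of them are simple, lie on $\re s=\frac12$, and are not zeros of any $L(s,\sigma\times\pi_{i'})$ with $i'\ne i$.}
\medskip

The proof begins by writing the mean square of a Dirichlet polynomial of length $q^A$ as the norm of a Poincar\'e series. Such norms are usually opened into Kloosterman sums, as in [Bl]. We use positivity instead. Proposition \ref{reduce} bounds the off-diagonal contribution by the probability that a certain random lattice has a very short vector. We then show that such vectors span a sublattice of rank $k\le 2A$, and expand the corresponding constant term in automorphic forms $\tau$ on $\GL_k$. The essential point, Proposition \ref{mass}, is that these $\tau$ have conductor only $m^{O(1)}$, a power of the {\it logarithm} of the length. In that range the known zero-free regions for $L(s,\pi_i\times\tilde\tau)$ give enough cancellation. The outcome is Theorem \ref{orth}, an analogue of Schur orthogonality on ${\rm U}(N)$, from which the last section deduces the limit law.

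Several of the tools are borrowed. The expansion along mirabolic subgroups is that of Piatetski-Shapiro and Shalika. Lemma \ref{stable} uses the canonical filtration of a lattice [Gr]. The root exchange in Lemma \ref{local} comes from [J-PS-S], and its interpretation as an isometry from [S-V]. The treatment of ratios through Schur functions and Giambelli's formula follows the work of [B-G] and [B-O-S] on random matrices. That local statistics, with the symmetry of the zeros, force almost all zeros onto the line was observed for $\zeta(s)$ in [G-L-S-S].

\section{\rm Preliminaries on $L$-functions and Poincar\'e series}\label{prelim}

Here we fix notation, collect the results to be quoted, and define the weights. Implied constants may depend on the $\pi_i$, on the constants in $\log q\asymp m\log m$, and on other fixed data, but never on $m$ or $\sigma$. The letter $c$ denotes a positive constant, not always the same.

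\medskip
{\it Test functions.} Let $\cG$ be the class of $a\in C_c^\infty(\R)$ such that
\[
\|a^{(n)}\|_\infty\le C^{n+1}(n\log^2(n+2))^n\qquad(n\ge0)
\]
for some $C$. It is closed under products, derivatives, affine substitutions and multiplication by exponentials. By the Denjoy-Carleman theorem it contains cutoff functions. Put $\hat a(z)=\int a(v)e^{vz}dv$. If $a$ is supported in $(-\infty,v_1]$, integration by parts gives
\begin{equation}\label{decay}
\hat a(z)\ll\exp(v_1\re z-|z|^{9/10})\qquad(\re z\ge0).
\end{equation}

{\it Rankin-Selberg $L$-functions.} Let $\tau,\tau'$ be isobaric sums of unitary cuspidal representations, of bounded degree. Write $C(\tau)\ge2$ for the analytic conductor, $\alpha_\tau(p)$ for the inverse roots of $L(s,\tau_p)$, and $t_\tau(p^l)$ for their power sums. By [L-R-S] and [M-S], these roots are at most $p^{1/2-c}$ in modulus, those of $L(s,\tau_p\times\tau'_p)$ are at most $p^{1-c}$, and the shifts in the gamma factor of $\tau$ have real part at least $c-\frac12$. The convexity bound and [S-T, Lemma 2.2] give, for $0<\eta<1$ and $\re s\ge1+\eta$,
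\begin{equation}\label{RS}
\sum_{p,l}\frac{|t_\tau(p^l)|^2}{l\,p^{l(1+\eta)}}\ll\log\frac{C(\tau)}\eta,\qquad
\log L(s,\tau\times\tau')\ll\log\frac{C(\tau)C(\tau')}\eta .
\end{equation}
We need three deeper facts. In them $\tau,\tau'$ are cuspidal and $\pi$ is one of the $\pi_i$.
\begin{itemize}
\item[(B)] $|L(1+it,\tau\times\tau')|$ and the residue of $L(s,\tau\times\tilde\tau)$ at $s=1$ are bounded below by fixed negative powers of $C(\tau)C(\tau')(1+|t|)$ and $C(\tau)$ respectively [Br1], [Br2]. Up to twists by $|\det|^{it}$, there are $Q^{O(1)}$ forms $\tau$ with $C(\tau)\le Q$ [B-T-Z].
\item[(T)] For each $\epsilon>0$ there is $c>0$ such that, with $\eta=c(C(\tau)(3+|\im s|))^{-\epsilon}$, one has $|L(s,\pi\times\tau)|\ge\eta$ for $\re s\ge1-\eta$ [T, Theorem 1.2].
\item[(J)] $\sum_p\sum_{l\ge2}|t_\pi(p^l)|^2p^{-l(1-c)}<\infty$ for some $c>0$ [J].
\end{itemize}

{\it Spectral expansion.} Write $G_k=\GL_k$, acting on row vectors and embedded in larger groups in the upper left corner. Let $N_k$ be the upper unipotent subgroup and $P_k$ the subgroup with last row $e_k$. The standard character $\psi$ of $\A/\Q$ defines $\psi(u)=\psi(\sum u_{i,i+1})$ on $N_k$. Let $\Delta_k(d)=\prod_{i<l\le k}|d_i/d_l|$ for diagonal $d$. Unipotent groups carry the self-dual measures. The groups $G_k$ and $P_k$ carry right Haar measures giving the $\Z_p$-points volume one.

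On $N_k\bs G_k(\Q_v)$ write $|\det h|\,dh=d_xh\,dx$, where $x=e_kh$. Put $L_p=L(1,\tau_p\times\tilde\tau_p)$ and $L_\infty=1$. The Whittaker model of $\tau_v$ has the invariant norm
\begin{equation}\label{norm}
\|V\|^2=L_v^{-1}\int_{e_kh=x}|V(h)|^2d_xh,
\end{equation}
independent of $x\ne0$ [Be], [Bar]. At an unramified prime the spherical function with $V(1)=1$ has norm one. For $B\in C_c^\infty(N_k\bs G_k,\psi)$, local or adelic, define the vector $B_\tau$ by $\langle B_\tau,V\rangle=\int_{N_k\bs G_k}B\overline V$. Then
\begin{equation}\label{spectral}
\int_{G_k(\Q)\bs G_k(\A)}\Big|\sum_{\gamma\in N_k(\Q)\bs G_k(\Q)}B(\gamma h)\Big|^2dh=\int\|B_\tau\|^2\frac{d\tau}{L^*(\tau)} .
\end{equation}
Here $\tau$ runs over isobaric sums of distinct unitary cuspidal representations, of total degree $k$. On each family of twists of the summands, $d\tau$ is a bounded multiple of Lebesgue measure, and $L^*(\tau)$ is the leading Laurent coefficient of $L(s,\tau\times\tilde\tau)$ at $s=1$. Formula (\ref{spectral}) combines Langlands' decomposition, in which the residual spectrum is not generic, with the comparison of Petersson and Whittaker norms ([F-L-O, Appendix A], [BP-C-Z, \S8.1]). By (B),
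\begin{equation}\label{count}
\int_{C(\tau)\le Q}\frac{d\tau}{L^*(\tau)}\ll Q^{O(1)} .
\end{equation}

{\it The family.} Let $G=G_m$, with centre $Z$. Let $K=\prod K_v$, where $K_\infty={\rm O}(m)$, $K_2$ is the upper triangular Iwahori subgroup, $K_q\subset G(\Z_q)$ consists of the matrices with last row $\equiv e_m$ modulo $q$, and $K_p=G(\Z_p)$ otherwise. The following local functions transform on the left by $\omega^{-1}$ under $Z$ and by $\psi$ under $N_m$.

At an odd prime $p$, for a partition $\lambda$, let $W_\lambda$ be right $K_p$-invariant and supported on $ZN_mp^\lambda K_p$, with $W_\lambda(p^\lambda)=\Delta_m^{1/2}(p^\lambda)$. We set $W_\lambda=0$ if $\lambda$ has more than $m$ rows, or if it has $m$ rows and $p=q$. At $2$, let $W_2\ne0$ be supported on $ZN_m\,{\rm diag}(2^{1-m},\dots,2^{-1},1)K_2$ and transform under $K_2$ by
\[
\kappa\mapsto\psi\big(\tfrac12(\kappa_{12}+\dots+\kappa_{m-1,m})+\tfrac14\kappa_{m1}\big).
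\]
It generates a finite sum of simple supercuspidal representations, of conductor $2^{m+1}$ [K-L]. At infinity, fix a real $\varphi\in\cG$ supported in $[0,\log2]$ with $\int\varphi^2=1$, and let $W_\infty$ be right $K_\infty$-invariant with
\[
W_\infty(d)=\Delta_m^{1/2}(d)\prod_{i<m}\varphi(x_i-x_m),\qquad d_i=e^{x_i}.
\]

Let $W=W_\infty W_2\prod_{p>2}W_\emptyset$, and scale the measure on $G(\A)$ so that $\|W\|=1$ in $L^2(ZN_m\bs G)$. The Poincar\'e series
\[
\cP_W(g)=\sum_{\gamma\in ZN_m(\Q)\bs G(\Q)}W(\gamma g)
\]
is cuspidal because of $W_2$, and Lemma \ref{arch} will show that it has norm one. The {\it weight} of $\sigma$ is the squared norm of the projection of $\overline{\cP_W}$ to $\sigma$. We write $\E$ for the weighted average. By [B-H], the arithmetic conductor of $\sigma\times\pi_i$ is $q^{n_i}e^{O(m)}$.

\medskip
{\it Derivatives.} Let $|\nabla^nf|^2=\sum|X_1\cdots X_nf|^2$, each $X_l$ running through a basis of the real Lie algebra which is orthonormal for the Hilbert-Schmidt norm. On spherical Whittaker functions, divided by $\Delta_m^{1/2}$, the Casimir operator is
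\begin{equation}\label{toda}
\Omega=-\sum_i\partial_{x_i}^2+8\pi^2\sum_ie^{2(x_i-x_{i+1})}+\frac{m^3-m}{12}.
\end{equation}
Leibniz' rule gives $\|\Omega^nW\|\le(mn)^{O(n)}$. Now $-\sum X^2$ is $\Omega$ plus twice the Casimir operator of $K_\infty$, and the latter is $O(m^2n^2)$ on $n$-th derivatives of a spherical vector $f$. Hence
\[
\|\nabla^{n+1}f\|^2\le\|\nabla^n\Omega f\|\,\|\nabla^nf\|+O(m^2n^2)\|\nabla^nf\|^2,
\]
and by induction
\begin{equation}\label{sob}
\|\nabla^nW\|\le(mn)^{O(n)}\qquad(n\ge1).
\end{equation}

{\it Polynomials.} Let $\mathcal H$ be the Hilbert space with orthonormal basis $s_{\boldsymbol\lambda}=\prod_{p>2}s_{\lambda(p)}$. Here $s_{\lambda(p)}$ is a Schur function in a set of variables attached to $p$, and almost all $\lambda(p)$ are empty. A {\it polynomial of length at most $X$} is a sum $F=\sum F_{\boldsymbol\lambda}s_{\boldsymbol\lambda}$ over $\prod p^{|\lambda(p)|}\le X$. Its value $F(\sigma)$ is obtained by substituting the $\alpha_\sigma(p)$. We call $F$ {\it reduced} if all its partitions have fewer than $m/2$ rows. Put
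\[
W^F=W_\infty W_2\sum F_{\boldsymbol\lambda}\prod_{p>2}W_{\lambda(p)} .
\]
Unfolding, with the formulas of Shintani [Sh] and (at $q$) Miyauchi [Mi], gives $\int\phi\,\cP_{W^F}=F(\sigma)\int\phi\,\cP_W$ for $\phi\in\sigma$. Therefore
\begin{equation}\label{meansq}
\E|F(\sigma)|^2=\|\cP_{W^F}\|^2 .
\end{equation}
The $W_\lambda$ are orthogonal unless their partitions differ by columns of height $m$. So $\|W^F\|=\|F\|$ if $F$ is reduced, and $\|W^F\|^2\le X^{1/m}\|F\|^2$ in general.

\section{\rm Long polynomials and short vectors}

The goal of this section is Proposition \ref{reduce}, which bounds the off-diagonal part of (\ref{meansq}). We fix an integer $A\ge1$ and a polynomial $F$ of length at most $X=q^A$. Put $\rho=2X^{1/m}=m^{O(1)}$. We write $\min\Lambda$ for the length of a shortest non-zero vector of a lattice, and spans are always taken over $\R$.

For $g\in G(\A)$, let $\Lambda=\Lambda(g)$ be the lattice of $x\in\Q^m$ with $xg_p\in\Z_p^m$ for all $p$, normed by $\|xg_\infty\|$. Let $\Lambda'\subset\Lambda$ be defined by $xg_q\in\Z_qe_m+q\Z_q^m$. Starting from $\Lambda_m=\Lambda$, let $v_j$ generate $\Lambda_j\cap\Q e_j$ and put $\Lambda_{j-1}=\Lambda_j/\Z v_j$. We rescale so that $\|v_m\|=1$.

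The function $W^F$ is supported on the set $\cS$ of $g\in ZN_m(\A)dK$ with $d$ diagonal, $d_m=1$, and
\[
|d_i|=2^{m-i}y_i/c_i\quad(i<m),\qquad 1\le y_i\le2,\quad c_i\ge1,\quad\prod c_i\le X .
\]
On $\cS$ we have $\|v_j\|=|d_j|$ and $\Lambda'=q\Lambda+\Z v_m$. A sublattice of rank $k$ has covolume at least a product of $k$ of the $\|v_i\|$. Consequently:
\begin{equation}\label{lat}
\begin{array}{l}
\text{every sublattice of $\Lambda_j$ has covolume at least $1/X$;}\\
\text{a sublattice of $\Lambda'$ of rank $k$ has covolume at least $q^{k-1}/X$;}\\
\text{for $t\ge1$, $\Lambda_j$ has at most $(3t)^mX$ vectors of length $\le t$.}
\end{array}
\end{equation}
The last statement follows by counting one coordinate at a time.

Let $U_j\subset N_m$ be the unipotent radical of type $(j,1,\dots,1)$. Put
\[
\Phi_j(g)=\sum_{\gamma\in N_j(\Q)\bs P_j(\Q)}W^F(\gamma g),
\]
and let $\nu_j$ be the measure $|\Phi_j|^2dg$ on $P_j(\Q)ZU_j(\A)\bs G(\A)$. The identity
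\[
\Phi_j(g)=\sum_{\gamma\in P_{j-1}(\Q)\bs G_{j-1}(\Q)}\Phi_{j-1}(\gamma g)
\]
is a Fourier expansion along the $j$-th column, on which $\Lambda_{j-1}$ does not depend. By Parseval's formula and unfolding,
\begin{equation}\label{chain}
\text{the isometry class of $\Lambda_{j-1}$ has the same law under $\nu_j$ and $\nu_{j-1}$.}
\end{equation}
In particular each $\nu_j$ has mass $\|W^F\|^2$, and likewise $\|\nabla^n\Phi_j\|=\|\nabla^nW^F\|$. Define
\[
\beta(F)=\nu_m\{\min\Lambda_{m-1}\le\rho/q\}.
\]

We shall twice replace a function by a constant term. Let $V\subset V^+$ be rational subspaces and $M=1+{\rm Hom}(\Q^m/V^+,V)$. Let $K'$ be the finite part of $K$, with $K_2$ replaced by the principal congruence subgroup of level $4$. A rational $x\in{\rm Lie}\,M$ is a {\it period} at $g$ if the finite part of $g^{-1}(1+x)g$ lies in $K'$. Its length is $\|g_\infty^{-1}xg_\infty\|$. Put $E=m^{c_0}$, with $c_0$ a large constant. We call $M$ {\it thin} at $g$ if its Lie algebra is spanned by periods of length at most $1/E$. This condition is invariant under $M(\A)$. The same definitions apply in $P_j$ when $e_j\in V^+$.

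\begin{lemma}\label{thin}
Let $f$ be smooth, left $M(\Q)$-invariant and right $K'$-invariant, and let $f^M$ be its average over $M(\Q)\bs M(\A)$. If $M$ is thin at $g$, then
\[
\int_{M(\Q)\bs M(\A)}|f(xg)-f^M(g)|^2dx\le E^{-2n}\int_{M(\Q)\bs M(\A)}|\nabla^nf(xg)|^2dx .
\]
\end{lemma}

\begin{proof}
By strong approximation, $x\mapsto f(xg)$ is a function on the flat torus ${\rm Lie}\,M(\R)/\{\text{periods}\}$. Its non-trivial characters have frequency at least $E$. Apply Parseval's formula.
\end{proof}

We use the lemma with $n=m^2$, choosing $c_0$ so large that $E^{-n}$ beats the bound (\ref{sob}) by a factor $e^{-m^2}$. Thinness is checked by transference [Ban]: the dual of a lattice $\Gamma$ of rank at most $m$ is spanned by vectors of length at most $m/\min\Gamma$. Thus if $\Gamma_1$ is spanned by vectors of length at most $t$ and $\min\Gamma_2\ge4mEt$, then $4\,{\rm Hom}(\Gamma_2,\Gamma_1)$ is spanned by elements of length at most $1/E$.

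\begin{prop}\label{reduce}
We have
\[
\big|\,\E|F(\sigma)|^2-\|W^F\|^2\big|\le e^{O(\sqrt m\log m)}\beta(F)+e^{-m^2}\|F\|^2 .
\]
In particular $\E|F(\sigma)|^2\le e^{O(\sqrt m\log m)}\|F\|^2$.
\end{prop}

\begin{proof}
Write $\cP=\cP_{W^F}=\sum\Phi_m(\gamma g)$, with $\gamma\in ZP_m(\Q)\bs G(\Q)$. Let $\mathfrak n(g)$ count the cosets with $\gamma g\in P_m(\Q)\cS$. They correspond to distinct rational lines. On $\cS$ the ratio $(\cov\Lambda)^{1/m}/\|v_m\|$ varies by a factor at most $\rho$. So for $g\in\cS$, each of these lines contains a non-zero vector of $\Lambda'$ of length at most $\rho$.

Since $\Lambda'/\Z v_m=q\Lambda_{m-1}$, it follows that $\nu_m\{\mathfrak n\ge2\}\le\beta(F)$. The set $\mathfrak n=1$ therefore contributes $\|W^F\|^2+O(\beta(F))$ to $\|\cP\|^2$. By Cauchy-Schwarz, the set $2\le\mathfrak n\le\mathfrak n_0$ contributes at most $\mathfrak n_0\beta(F)$.

We claim that, for a suitable $\mathfrak n_0=e^{O(\sqrt m\log m)}$, the inequality $\mathfrak n(g)>\mathfrak n_0$ forces the unipotent radical $M_V$ of the stabilizer of some proper non-zero subspace $V$ to be thin at $g$. Let $s=\lceil\sqrt m\rceil$ and $t_i=(5mE)^i\min\Lambda'$. By (\ref{lat}), the vectors of $\Lambda'$ of length at most $\rho$ span a space of dimension at most $A+1$. Hence $\mathfrak n(g)\le(3\rho/\min\Lambda')^{A+1}$, and we may assume that $t_{2s}<X^{-1/s}$.

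Let $V_i$ and $V_i'$ be spanned by the vectors of length at most $t_i$ in $\Lambda$ and $\Lambda'$. For $i\le2s$ they are non-zero, and of dimension less than $s$ by (\ref{lat}). So for some $i<2s$ both are unchanged when $i$ is increased by one. The two quotient lattices then have minimum at least $4mEt_i$. There are two cases.
\begin{itemize}
\item If $V_i'\cap\Lambda'\subset q\Lambda$, take $V=V_i'$ and $x\in{\rm Hom}(\Lambda'/V\cap\Lambda',V\cap\Lambda')$.
\item Otherwise $\Lambda'=q\Lambda+V_i\cap\Lambda'$. Take $V=V_i$ and $x\in{\rm Hom}(\Lambda/V\cap\Lambda,V\cap\Lambda)$.
\end{itemize}
In both cases $x$ maps $\Lambda$ into $\Lambda$ and $\Lambda'$ into $q\Lambda$. So $4x$ is a period, and transference proves the claim.

At most one $V$ of each dimension is thin at a given $g$. Indeed, for distinct $V,V'$ of equal dimension the trace pairing between ${\rm Lie}\,M_V$ and ${\rm Lie}\,M_{V'}$ is non-zero, while on short periods it takes integer values of modulus less than one. Since $\cP$ is cuspidal, Lemma \ref{thin} now bounds the contribution of $\mathfrak n>\mathfrak n_0$ by $mE^{-2n}\|\nabla^n\cP\|^2$. Finally $\mathfrak n\le e^{O(m\log m)}$ everywhere by (\ref{lat}), so $\|\nabla^n\cP\|^2\le e^{O(m\log m)}\|\nabla^nW^F\|^2$, and (\ref{sob}) completes the proof.
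\end{proof}

The same geometry controls the archimedean parameters $\mu_1,\dots,\mu_m$ of $\sigma$.

\begin{lemma}\label{arch}
We have $\|\cP_W\|=1$. The set $\cF_m'$ of $\sigma$ with $\max|\re\mu_i|\le m^{-1/3}$ and $\sum|\mu_i|^2\le m\log m$ has probability tending to $1$.
\end{lemma}

\begin{proof}
Consider $W$, $\Omega W$, and the convolutions of $W$ with smooth bi-$K_\infty$-invariant functions supported in the ball of radius $m+1$ in ${\rm PGL}_m(\R)$. On their supports $|d_i/d_m|\ge e^{-2m-2}>1/q$, so $\pm v_m$ are the only shortest vectors of $\Lambda'$. At most one line contributes to the Poincar\'e series at any point, and $W'\mapsto\cP_{W'}$ is an isometry on the span of these functions.

By (\ref{toda}) and $\int\varphi\varphi'=0$, we get $\E(-\sum\mu_i^2)=O(m)$. As $|\re\mu_i|\le\frac12$, this gives $\E\sum|\mu_i|^2\ll m$.

Next let $\epsilon_k$ be the $k$-th elementary symmetric function of the numbers $e^{\sqrt m\mu_i}$. It has exponential type at most $m$, and $|\epsilon_k|\le m^k$ for imaginary $\mu$. The archimedean Whittaker space is tempered, being induced from an amenable group. The spherical Paley-Wiener theorem [H], with an approximate identity and Fatou's lemma, therefore gives $\E|\epsilon_k|^2\le m^{2k}$. With probability $1-O(m^{-2})$ we have $|\epsilon_k|\le m^{2k}$ for all $k$, and then $|e^{\sqrt m\mu_i}|\le2m^2$ for all $i$. The real parts of the $\mu_i$ are symmetric about $0$, and the lemma follows.
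\end{proof}

\section{\rm An upper bound on the mass of short vectors}

In this section we bound $\beta(F)$ in terms of automorphic forms of bounded degree. Four lemmas precede the result. The first locates a sublattice along which a constant term may be taken, the second computes that constant term, and the last two estimate its local factors. Fix $0<\epsilon<\frac12$ and put
\[
\delta=m^{-1/4}.
\]

\begin{lemma}\label{stable}
There is $R=m^{O(1)}$ with the following property. Suppose that lattices $\Lambda_j$ satisfy the first line of {\rm(\ref{lat})}, that $\Lambda_{j-1}\simeq\Lambda_j/\Z v_j$ with $\|v_j\|\ge1$ for $m/2\le j<m$, and that $\min\Lambda_{m-1}\le\rho/q$. Then for one such $j$ there are a primitive sublattice $\Gamma\subset\Lambda_j$ of rank $1\le k\le2A$, not containing $v_j$, and a number $t\le q^{\epsilon-1}$, such that
\begin{itemize}
\item[\rm(a)] $\Gamma$ is spanned by vectors of length at most $t$, and $\min(\Lambda_{j-1}/\bar\Gamma)\ge4mEt$;
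\item[\rm(b)] $\cov\bar\Gamma\ge R^{-1}\cov\Gamma$.
\end{itemize}
Here $\bar\Gamma$ is the saturation of the image of $\Gamma$ in $\Lambda_{j-1}$.
\end{lemma}

\begin{proof}
For $\epsilon/3-1\le x/\log q\le2\epsilon/3-1$, put
\[
f_j(x)=\min_{\Gamma\subset\Lambda_j}(\log\cov\Gamma-x\,{\rm rank}\,\Gamma).
\]
Projecting a minimizer shows that $f_{j-1}\le f_j$, and that $f_{j-1}\le f_j+x$ if the minimizer contains $v_j$. Hence $-\log X\le f_j\le f_{m-1}<0$. Each $f_j$ is concave and piecewise linear, with integer slopes between $-2A$ and $-1$.

Divide the range of $x$ into $4A+1$ equal intervals. Summing over $j$, we find one $j$ for which $f_j-f_{j-1}\le\log R$ at all the endpoints, where $\log R\ll m^{-1}\log X\ll\log m$. On one of the intervals, say $[x_0,x_1]$, both functions are linear. Since $x_1-x_0\gg\log q$, they have the same slope $-k$. Let $\Gamma\subset\Lambda_j$ and $\Gamma'\subset\Lambda_{j-1}$ be minimizers on this interval. Then $v_j\notin\Gamma$, as $|x|>\log R$.

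Compare $\Gamma$ with its sublattices of rank $k-1$ at $x_0$. Minkowski's second theorem shows that $\Gamma$ is spanned by vectors of length at most $t=O(e^{x_0})$. Comparing $\Gamma'$ with larger lattices at $x_1$ gives $\min(\Lambda_{j-1}/\Gamma')\ge e^{x_1}$. So $\bar\Gamma=\Gamma'$, and (a) and (b) follow.
\end{proof}

Now fix $j$ and $k$. Write $P=P_j$ and $N=N_j$, and let $Q\subset P$ be the stabilizer of $V=\langle e_1,\dots,e_k\rangle$. Then $Q=M\rtimes(G_k\times P')$, where
\[
M=1+{\rm Hom}(\Q^j/(V+\Q e_j),V)
\]
and $P'$ is the copy of $P_{j-k}$ in the lower right corner. Put $N'=N\cap P'$ and $Y=MN'$.

\begin{lemma}\label{constant}
Let $\cW\in C_c^\infty(N(\A)\bs P(\A),\psi)$ and $\Phi(g)=\sum_{N(\Q)\bs P(\Q)}\cW(\gamma g)$. Then
\[
\Phi^M(g)=\sum_{\gamma'\in N'(\Q)\bs P'(\Q)}\Psi(\gamma'g),\qquad
\Psi(g)=\sum_{\gamma\in N_k(\Q)\bs G_k(\Q)}\int_{M(\A)}\cW(x\gamma g)\,dx .
\]
\end{lemma}

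\begin{proof}
The space $P/Q$ parametrizes the $k$-dimensional subspaces not containing $e_j$. Its $N$-orbits are represented by the coordinate subspaces, indexed by $k$-element sets $I\subset\{1,\dots,j-1\}$. If $I\ne\{1,\dots,k\}$, there is $i\notin I$ with $i+1\in I$. The corresponding conjugate of $M$ contains the simple root group $(i,i+1)$, on which $\psi$ is non-trivial, so the orbit contributes zero. For the remaining orbit $N\cap Q=N_kN'$, and the sum over $M(\Q)$ unfolds.
\end{proof}

For $\cW$ local or adelic, define
\[
B_g(h)=|\det h|^{(j-k)/2}\int_M\cW(xhg)\,dx\quad(h\in G_k),\qquad \cA[\cW](g)=(B_g)_\tau .
\]
On the support of the integrand the wedge of the last $j-k$ rows of $xh$ is bounded. This bounds the lower left block of $xh$, and then confines $h$ to a compact set modulo $N_k$. So $B_g\in C_c^\infty(N_k\bs G_k,\psi)$. Left translation by $h$ multiplies the measure on $Y\bs P$ by $|\det h|^{j-k}$. Thus $\|\cA[\cW](g)\|^2$ can be integrated over $G_kY\bs P$, and we denote the integral by $\|\cA[\cW]\|^2$. It matters that the next bound has no constant depending on $j$.

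\begin{lemma}\label{local}
At every place $v$ we have $\|\cA[\cW]\|^2\le L_v\|\cW\|^2$.
\end{lemma}

\begin{proof}
Suppose first that $j=k+1$. Then $G_k\bs P$ is represented by the unipotent matrices $u(y)$ with last column $y\in\Q_v^k$, and
\[
\langle\cA(u(y)),V\rangle=\int\psi(x\cdot y)\int_{e_kh=x}|\det h|^{-1/2}\cW(h)\overline{V(h)}\,d_xh\,dx .
\]
By (\ref{norm}), the inner integral is a functional of $V$ with squared norm at most $L_v\int|\cW|^2|\det h|^{-1}d_xh$. Plancherel's formula in $x$ gives the result.

In general, for $k<i\le j$, define $\cA_i$ like $\cA$, but integrating only over rows $k+1,\dots,i-1$ of $M$ and using the exponent $(2i-j-k)/2$. Let $H_i$ be generated by $G_k$, $N'$, these rows, and the root groups $(l,l')$ with $l\le k$ and $l'>i$. Then $\cA_i$ is left invariant under these rows and root groups, transforms by $\psi$ under $N'$, and $\|\cA_i\|^2$ is a density on $H_i\bs P$. Call its integral $I_i$. The first case, applied to the restrictions to $P_{k+1}$ of the right translates of $\cW$, multiplied by $|\det|^{-(j-k-1)/2}$, gives $I_{k+1}\le L_v\|\cW\|^2$ by Fubini's theorem.

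Let $x\in\Q_v^k$ run over row $i$ of $M$, and $y\in\Q_v^k$ over the first $k$ entries of column $i+1$. Their commutator has the single off-diagonal entry $x\cdot y$, in position $(i,i+1)$. Hence
\[
\cA_{i+1}(yg)=\int\cA_i(xyg)\,dx=\int\psi(x\cdot y)\cA_i(xg)\,dx .
\]
By Plancherel, $\int\|\cA_{i+1}(yg)\|^2dy=\int\|\cA_i(xg)\|^2dx$. Integrating over the quotient of $P$ by the group $H_i\{x\}=H_{i+1}\{y\}$ gives $I_{i+1}=I_i$. Finally $I_j=\|\cA[\cW]\|^2$.
\end{proof}

For $g\in P(\Q_v)$, using Euclidean or maximum norms, put
\[
\hgt(g)=\|e_1g\wedge\dots\wedge e_kg\|,\quad
\theta(g)=\frac{\|e_1g\wedge\dots\wedge e_kg\wedge e_j\|}{\hgt(g)},\quad
D(g)=\frac{|\det g|}{\hgt(g)} .
\]
For adelic $g$ take the products over $v$. Both $\theta\le1$ and $D$ are left $G_kY$-invariant. If $d$ is the diagonal part of $g$ in the Iwasawa decomposition, then $\hgt(g)\ge|d_1\cdots d_k|$, so
\begin{equation}\label{Dbound}
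D(g)\le|d_{k+1}\cdots d_{j-1}| .
\end{equation}

Let $p$ be odd. For $\lambda$ with fewer than $j$ rows, let $\cW_\lambda$ be the right $P(\Z_p)$-invariant Whittaker function supported on $Np^\lambda P(\Z_p)$, with value $\Delta_{j-1}^{1/2}(p^\lambda)$ at $p^\lambda$. These functions are orthonormal. For $f=\sum f_\lambda s_\lambda$ put
\[
f^\delta=\sum p^{\delta|\lambda|}f_\lambda s_\lambda,\qquad
T_pf=D^\delta\cA\Big[\sum p^{\delta|\lambda|}f_\lambda\cW_\lambda\Big].
\]
If $\tau_p$ is unramified, let ${\bf e}_p$ be the right $P(\Z_p)$-invariant section supported on $G_kYP(\Z_p)$ whose value at $1$ is the normalized spherical vector. It has norm one.

\begin{lemma}\label{unram}
We have $\|T_pf\|^2\le L_p\|f^\delta\|^2$. If $\tau_p$ is unramified, then $T_pf=\vartheta{\bf e}_p+{\bf r}$, where
\[
\vartheta=f^\delta\big(p^{-1/2}\overline{\alpha_\tau(p)}\big),\qquad{\bf r}\perp{\bf e}_p,\qquad
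\|{\bf r}\|^2\le p^{-2\delta}\big(L_p\|f^\delta\|^2-|\vartheta|^2\big).
\]
\end{lemma}

\begin{proof}
By (\ref{Dbound}), $D\le1$ on the support of $\cW_\lambda$. Equality forces $\lambda_{k+1}=0$, and forces the first $k$ rows of $up^\lambda$, $u\in N$, to have the form $h(I_k,y)$ with $y$ integral. So it occurs only on $G_kYP(\Z_p)$, and elsewhere $D\le1/p$.

It remains, by Lemma \ref{local}, to compute the value at $1$. Let $x\in M$ and suppose $\cW_\lambda(hx)\ne0$. As $D(hx)=1$, we have $\lambda_{k+1}=0$. The wedge of the last $j-k$ rows of $hx$ then has norm one, so $x$ is integral. Therefore
\[
B_1(h)=|\det h|^{1-(j-k)/2}\cW_\lambda(h),\qquad B_1(p^\lambda)=p^{-|\lambda|/2}\Delta_k^{1/2}(p^\lambda).
\]
Shintani's formula gives the stated $\vartheta$.
\end{proof}

Define $T_\tau$ on reduced polynomials by linearity from $T_\tau s_{\boldsymbol\lambda}=\bigotimes_{p>2}T_ps_{\lambda(p)}$. The product converges in norm, because
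\begin{equation}\label{ysum}
\sum_pp^{-2\delta}\sum_{l\ge1}\frac{|t_\tau(p^l)|^2}{l\,p^l}\ll\log(mC(\tau)).
\end{equation}
Here (\ref{RS}) treats bounded $l$, and the pointwise bound on $\alpha_\tau(p)$ treats large $l$.

\begin{prop}\label{mass}
There is a constant $c_1$ such that, for reduced $F$,
\[
\beta(F)\le e^{-m^2}\|F\|^2+\sum_{k\le2A}q^{-2k\delta(1-\epsilon)+o(\delta)}
\int\|T_\tau F\|^2\min\Big(1,\frac{m^{c_1}}{C(\tau)}\Big)^m\frac{d\tau}{L^*(\tau)},
\]
where $\tau$ has degree $k$.
\end{prop}

\begin{proof}
By (\ref{chain}) the measures $\nu_j$ can be glued into one joint law, under which consecutive copies of $\Lambda_{j-1}$ are isometric. Since $F$ is reduced, $\|v_j\|\ge1$ for $j\ge m/2$. By Lemma \ref{stable}, $\beta(F)$ is at most the sum over $j$ and $k$ of the $\nu_j$-measure of the set on which some $\Gamma$ satisfies (a) and (b). Fix $j$ and $k$.

{\it Restriction to $P$.} The support of $W^F$ lies in the union of the sets $ZU_jP(\A)bK$. Here $b$ runs over a compact family of diagonal matrices which commute with $P$, are trivial at odd primes, and have $b_m=1$ and $|b_j|\ge1$. On this union Haar measure is the product of a left Haar measure on $ZU_jP$ and measures in $b$ and $K$. Put
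\[
\cW(g)=|\det g|^{-(m-j+1)/2}W^F(gb)\qquad(g\in P(\A)).
\]
Then $\nu_j$ is the integral over $b$ of the measures $|\Phi|^2dg$ on $P(\Q)\bs P(\A)$, and $\Lambda_j$ is $\Lambda(g)$ dilated by $|b_j|$. Moreover $\cW=\cW_\infty\cW_2\sum F_{\boldsymbol\lambda}\prod\cW_{\lambda(p)}$. We suppress the integration over $b$. With that convention $\cW_\infty\cW_2$ has norm one and satisfies (\ref{sob}).

{\it Passing to the constant term.} Unfold the sum over $\Gamma$. We must integrate $|\Phi|^2$ over the part of $Q(\Q)\bs P(\A)$ where $V\cap\Lambda_j$ satisfies (a) and (b). This set is $M(\A)$-invariant, and $M$ is thin on it by (a). By (\ref{lat}), a lattice in the support of $\Phi$ has at most $e^{O(m\log m)}$ such sublattices. So Lemma \ref{thin} lets us replace $|\Phi|^2$ by $2|\Phi^M|^2$, at a total cost of at most $e^{-m^2}\|F\|^2$.

On the same set $\hgt\le q^{-k(1-\epsilon)}$ and $\theta=\cov\bar\Gamma/\cov\Gamma\ge1/R$. We keep only these two conditions, which are invariant under $MP'(\A)$. Apply Lemma \ref{constant}, and Parseval's formula along the columns of $P'$. The integral of $|\Phi^M|^2$ is then at most
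\[
q^{-2k\delta(1-\epsilon)}\int_{G_k(\Q)Y(\A)\bs P(\A),\ \theta\ge1/R}|\Psi|^2\hgt^{-2\delta}dg .
\]
Since $\hgt^{-\delta}=D^\delta|\det|^{-\delta}$, formula (\ref{spectral}) turns the last integral into
\begin{equation}\label{expanded}
\int\int_{G_kY(\A)\bs P(\A),\ \theta\ge1/R}\big\|D^\delta\cA[\,|\det|^{-\delta}\cW](g)\big\|^2dg\,\frac{d\tau}{L^*(\tau)} .
\end{equation}

{\it The conductor of $\tau$.} Work at one place. The distance from $e_j$ to $Vg$ is $\theta_v$, so there is a projection onto $Vg$ which kills $e_j$ and has norm at most $1/\theta_v$ (at most $2/\theta_v$ if $v=\infty$). Changing $g$ by $G_kM$, we may assume that its first $k$ rows are orthonormal and that this projection kills its other rows. The map $x\mapsto g^{-1}xg$ on $k\times k$ matrices then obeys the same norm bound.

At a finite place it follows that $B_g$ is right invariant under the principal congruence subgroup of level $1/\theta_p$, or $4/\theta_p$ if $p=2$. A representation of $G_k(\Q_p)$ with a vector of principal level $p^e$ has conductor at most $p^{ke}$ [M-Y]. So only $\tau$ of arithmetic conductor at most $(4R)^k=m^{O(1)}$ occur in (\ref{expanded}).

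At infinity let $\mathcal Z$ be one of a fixed set of generators of the centre of the enveloping algebra of $\mathfrak{gl}_k$. If $\theta_\infty\ge1/R$, then $\mathcal Z^nB_g$ is a combination, with coefficients of total size $m^{O(n)}$, of the functions $B_g$ formed from derivatives of $|\det|^{-\delta}\cW_\infty$ of order $O(n)$. On the other hand $\mathcal Z$ acts on $\tau_\infty$ by a scalar. When $C(\tau_\infty)$ is large, this scalar is at least $C(\tau_\infty)^c$ for some generator. Take $n$ to be a large multiple of $m$ and apply Lemma \ref{local} to the derivatives. By (\ref{sob}), the bound for the archimedean integral gains a factor $\min(1,m^{O(1)}/C(\tau_\infty))^m$.

{\it Conclusion.} Now drop the condition on $\theta$ at the finite places. The odd primes contribute $\|T_\tau F\|^2$. On the support of $\cW_2$, $|\det|$ is constant and is at least $D$. On the support of $\cW_\infty$, both $D$ and $|\det|^{-1}$ are at most $2^m$ by (\ref{Dbound}). By Lemma \ref{local} these two places contribute $e^{O(m\delta)}$ times the gain just found. Since $e^{O(m\delta)}m^{O(1)}=q^{o(\delta)}$, the proposition follows.
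\end{proof}

\section{\rm Orthogonality relations for ratios}

We shall now apply Propositions \ref{reduce} and \ref{mass} to polynomials built from ratios of $L$-functions. Put $\ell_i=n_i\log q$ and, for $\re z>0$,
\[
L_i(z)=\prod_{p>2}\sum_\lambda s_\lambda(\alpha_{\pi_i}(p))\,p^{-|\lambda|(1/2+z/\ell_i)}s_\lambda\ \in\mathcal H .
\]
This is a Dirichlet series $\sum_n\lambda_i(n)n^{-1/2-z/\ell_i}$ with polynomial coefficients. By the Cauchy identity [Ma], its value at $\sigma$ is the series for $L(\frac12+z/\ell_i,\sigma\times\pi_i)$. Indeed the Euler factor at $2$ is trivial, and at each odd prime one of $\sigma,\pi_i$ is unramified. For $a,b\in\cG$ put
\[
S_i(a)=\sum_n\frac{\lambda_i(n)}{\sqrt n}\,a\Big(\frac{\log n}{\ell_i}\Big),
\]
and define $\cM_i(b)$ in the same way from $1/L_i$. Let
\begin{align}
H_i(a,b)&=\int_0^\infty\Big(S_i(a(\cdot-x))\,\cM_i(b(\cdot+x))-a(-x)b(x)\Big)dx\label{hook}\\
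&=\frac1{(2\pi i)^2}\iint\frac{L_i(z)/L_i(w)-1}{w-z}\,\hat a(z)\hat b(w)\,dz\,dw .\label{hook2}
\end{align}
This is a polynomial of length $q^{O(1)}$, where the exponent grows with the support of $b$. It plays the role of a hook Schur function. Differentiating the integrand of (\ref{hook}) gives
\begin{equation}\label{pieri}
S_i(a)\cM_i(b)=a(0)b(0)+H_i(a',b)-H_i(a,b').
\end{equation}
Write $\langle a,a^*\rangle=\int_0^\infty a\overline{a^*}$.

\begin{thm}\label{orth}
Let
\[
\mathcal D=\prod_i\det\big(H_i(a_{is},b_{it})\big)_{s,t\le d_i},\qquad
\mathcal D^*=\prod_i\det\big(H_i(a^*_{is},b^*_{it})\big)_{s,t\le d_i^*},
\]
where $d_i,d_i^*\ge0$, all functions lie in $\cG$, and the $a_{is},a_{is}^*$ are supported in $(-\infty,1-2\epsilon]$. Then
\[
\E\big(\mathcal D(\sigma)\overline{\mathcal D^*(\sigma)}\big)\longrightarrow
\prod_i{\bf 1}_{d_i=d_i^*}\det\big(\langle a_{is},a^*_{it}\rangle\big)\det\big(\langle b_{is},b^*_{it}\rangle\big).
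\]
The convergence is uniform when the supports and the constants $C$ of the test functions are bounded.
\end{thm}

\begin{proof}
Take $\re w<\re z$ in (\ref{hook2}) and omit the term $-1$. This adds to $H_i$ a constant independent of $m$. Expanding in minors, we see that $\mathcal D$ is a fixed linear combination of polynomials
\begin{equation}\label{F}
F=\int\cE(z,w)\prod_i\det\Big(\frac1{w_{it}-z_{is}}\Big)\prod_{i,s}\hat a_{is}(z_{is})\hat b_{is}(w_{is})\frac{dz_{is}\,dw_{is}}{(2\pi i)^2},
\end{equation}
formed from subfamilies of the test functions, where $\cE=\prod_{i,s}L_i(z_{is})/L_i(w_{is})$.

{\it The inner product in $\mathcal H$.} Use the lines $\re w=1$, $\re z=2$. By the Cauchy identity, $\langle\cE(z,w),\cE^*(\bar z^*,\bar w^*)\rangle$ is the product, over all pairs of indices, of
\[
\frac{\zeta_{ii'}(z/\ell_i+z^*/\ell_{i'})\,\zeta_{ii'}(w/\ell_i+w^*/\ell_{i'})}
{\zeta_{ii'}(z/\ell_i+w^*/\ell_{i'})\,\zeta_{ii'}(w/\ell_i+z^*/\ell_{i'})}.
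\]
Here $\zeta_{ii'}(s)$ is $L(1+s,\pi_i\times\tilde\pi_{i'})$, up to finitely many Euler factors. At $s=0$ it has a simple pole if $i=i'$, and is finite and non-zero otherwise. The quotient therefore tends to $1$ if $i\ne i'$, and to
\[
\frac{(z+w^*)(w+z^*)}{(z+z^*)(w+w^*)}
\]
if $i=i'$. It is bounded by a polynomial in the variables: use the Laurent expansion when they are all at most $c\log q$, and (\ref{RS}) otherwise. So dominated convergence applies.

By Cauchy's determinant formula, for each $i$ the two determinants and the limiting quotients multiply to
\[
\det\begin{pmatrix}\dfrac1{w_t-z_s}&\dfrac1{w_t+w^*_{t'}}\\[10pt]\dfrac{-1}{z^*_{s'}+z_s}&\dfrac1{w^*_{t'}-z^*_{s'}}\end{pmatrix}.
\]
Each variable occurs in one row or one column, so we may integrate entry by entry. The off-diagonal blocks become $\langle b,b^*\rangle$ and $-\langle a,a^*\rangle$. The diagonal blocks become the constants that were added to the $H_i$, conjugated in the second block. By Laplace expansion, removing those constants replaces the diagonal blocks by zero. Thus $\langle\mathcal D,\mathcal D^*\rangle$ has the stated limit.

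{\it Reduction of $F$.} Let $\cE_p$ be the Euler factor of $\cE$. Put
\[
x_p=\Big(\frac{p^{-l(1/2-\delta)}}{\sqrt l}\sum_{i,s}t_{\pi_i}(p^l)\big(p^{-lz_{is}/\ell_i}-p^{-lw_{is}/\ell_i}\big)\Big)_{l\ge1},\qquad
y_p=\Big(\frac{t_\tau(p^l)}{\sqrt{l\,p^l}}\Big)_{l\ge1}.
\]
When all variables have real part at least $1$, these sequences are bounded in $\ell^2$, and $\|\cE_p^\delta\|^2=\exp\|x_p\|^2$. This norm remains bounded if $\delta$ is replaced by a small constant. Hence the partitions with at least $m/2$ rows contribute $O(p^{-cm})$ to $\|\cE_p\|^2$.

Let $\cE_p^-$ and $F^-$ be obtained by deleting these partitions. Since $\|\cE\|\le m^{O(1)}$, we get $\|F-F^-\|\ll e^{-cm}$. By the last assertion of Proposition \ref{reduce}, $F-F^-$ is negligible on the family as well.

{\it The bound for $T_\tau F^-$.} At odd primes where $\tau$ is unramified we have $L_p=\exp\|y_p\|^2$, and Lemma \ref{unram} gives
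\[
T_p\cE_p^-=e^{\langle x_p,y_p\rangle}({\bf e}_p+{\bf f}_p),\qquad
\|{\bf f}_p\|^2\le p^{-2\delta}\big(e^{\|x_p-y_p\|^2}-1\big)\ll p^{-2\delta}(\|x_p\|^2+\|y_p\|^2).
\]
The sum of these bounds is $O(\log(mC(\tau)))$. For $y_p$ this is (\ref{ysum}). For $x_p$ use (\ref{RS}) when $l=1$ and (J) when $l\ge2$. Each remaining prime costs a bounded factor. Since ${\bf f}_p\perp{\bf e}_p$, it follows that $T_\tau F^-$ is given by (\ref{F}), on lines far to the right, with $\cE$ replaced by
\[
\mathcal U(z,w)\prod_{i,s}\frac{L(1-\delta+z_{is}/\ell_i,\pi_i\times\tilde\tau)}{L(1-\delta+w_{is}/\ell_i,\pi_i\times\tilde\tau)} .
\]
The vector-valued function $\mathcal U$ is holomorphic, with norm $(mC(\tau))^{O(1)}$, when all real parts are at least $1$. Moving to $\re w_{is}=2\delta\ell_i$ and $\re z_{is}=2\delta\ell_i+1$, we obtain from (\ref{RS})
\begin{equation}\label{crude}
\|T_\tau F^-\|\le q^{O(\delta)}C(\tau)^{O(1)} .
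\end{equation}

Suppose now that $C(\tau)\le m^{c_1+1}$. Indent each $w$-contour to $\re w=1$ for $|\im w|\le3m$. By (T), applied with a small enough exponent, no zero is crossed and the reciprocal $L$-functions are $m^{O(1)}$. Next indent each $z$-contour to $\re z=2$, up to a height between $m$ and $2m$ which is at distance at least $2$ from the ordinates of the poles. Around the poles crossed, which have real part $\delta\ell_i$, we leave the boundary of the union of the unit discs centred at them.

On all these contours $|w_{it}-z_{is}|\ge1$, and the numerators are $m^{O(1)}$ by convexity and (\ref{RS}). Since $\delta\ell_i=o(m^{9/10})$, (\ref{decay}) shows that the $\hat a$ and $\hat b$ have bounded integrals over the indented lines. On the loops $\hat a_{is}\ll q^{(1-2\epsilon)\delta n_i}$.

The poles are simple, and the Cauchy determinant vanishes when two of its $z$-variables coincide. So a term is zero if, for some $i$, more variables lie on loops than there are poles inside them. Each such pole comes from a summand $\pi_i|\det|^{it}$ of $\tau$ with $|t|\le2m/\ell_i=o(1)$. For large $m$ a summand can serve only one index $i$. The degrees $n_i$ of the variables on loops thus add up to at most $k$, and
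\begin{equation}\label{sharp}
\|T_\tau F^-\|\le m^{O(1)}q^{k\delta(1-2\epsilon)} .
\end{equation}

{\it Conclusion.} Insert (\ref{count}), (\ref{crude}) and (\ref{sharp}) in Proposition \ref{mass}. The range $C(\tau)>m^{c_1+1}$ contributes $O(q^{-c})$, and we find
\[
\beta(F^-)\le q^{-\epsilon\delta}\le\exp(-c\,m^{3/4}\log m).
\]
The same holds for linear combinations of such polynomials. This beats the loss in Proposition \ref{reduce}. By polarization, $\E(\mathcal D\overline{\mathcal D^*})=\langle\mathcal D,\mathcal D^*\rangle+o(1)$.
\end{proof}

\section{\rm The limit law and zeros on the critical line}

It remains to pass from polynomials to the $L$-functions themselves. From now on everything is evaluated at $\sigma$, so that $L_i(z)=L(\frac12+z/\ell_i,\sigma\times\pi_i)$ is entire. We drop the index $i$ when possible, and write $\E'$ for the part of the average coming from $\cF_m'$.

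The functional equation reads $L(z)=\cX(z)\overline{L(-\bar z)}$. On $\cF_m'$ we have $\sum\log(2+|\mu_l|)\ll m\log\log m=o(\ell)$, and the poles of the gamma factor stay a fixed distance to the left of the critical line. So $\cX$ is holomorphic for $\re z\le c\ell$ and has modulus one on the imaginary axis. By Stirling's formula,
\begin{equation}\label{Xlim}
|\cX(z)|\to e^{-\re z}\quad\text{locally uniformly,}
\end{equation}
and $|\cX(z)|\le e^{(3+o(1))\ell}(|z|/\ell)^{3mn_i}$ on $\re z=-3\ell$.

Let $a\in\cG$ be supported in $[v_0,\infty)$. Integrating by parts $3mn_i+2$ times in $\hat a$ gives
\begin{equation}\label{tail}
\int_{\re z=-3\ell}|\cX(z)\hat a(z)|\,|dz|\le e^{(3-3v_0+o(1))\ell},
\end{equation}
uniformly under translation of $a$. On that line, the terms $n\ge e^{v\ell}$ of $\overline{L(-\bar z)}$ have total size at most $e^{-v\ell+O(m)}$. Shifting the contour in $S(a)=\frac1{2\pi i}\int L\hat a$, we obtain on $\cF'_m$
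\begin{equation}\label{afe}
S(a)\ll q^{-\eta}\ \text{ if }v_0\ge1+\eta,\qquad L(\alpha)=S(\chi e^{-\alpha v})+O(q^{-1}).
\end{equation}
In the second formula $\alpha$ is bounded and $\chi\in\cG$ equals $1$ on $[0,2]$. To prove it, extend $\chi$ by $1$ on the negative axis, which gives the transform a pole of residue $1$ at $z=\alpha$. By Proposition \ref{reduce}, $\E|\cM(b)|^2=q^{o(1)}$. So the errors in (\ref{afe}) remain negligible after multiplication by $\cM(b)$.

\begin{lemma}\label{edge}
For all $a,b\in\cG$, with the same uniformity as in Theorem \ref{orth},
\[
\E'|H(a,b)|^2\le\int_0^1|a|^2\int_0^\infty|b|^2+o(1).
\]
\end{lemma}

\begin{proof}
Fix a small $\eta>0$. By a partition of unity write $a=a_0+a_1+a_2$, with supports in $(-\infty,1-\eta]$, $[1-2\eta,1+2\eta]$ and $[1+\eta,\infty)$, and with $a_1\ll1$, $a_1'\ll1/\eta$. Theorem \ref{orth} treats $a_0$, and $a_2$ is negligible by (\ref{hook}) and (\ref{afe}). It suffices to show that $\E'|H(a_1,b)|^2\ll\eta+o(1)$.

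By (\ref{afe}), only $0\le x\le3\eta$ matters in (\ref{hook}). Let $\chi\in\cG$ be real, equal to $1$ on $[0,7]$ and supported in $[-1,8]$. By (\ref{tail}), for these $x$,
\[
S(a_1(\cdot-x))=\frac1{2\pi i}\int_{\re z=0}\cX(z)\hat a_1(z)e^{xz}\sum_n\frac{\overline{\lambda(n)}}{n^{1/2-z/\ell}}\,\chi\Big(\frac{\log n}{\eta\ell}\Big)dz+O(q^{-\eta/2}).
\]
By Plancherel, deleting $\cX$ does not change the norm of this integral in $L^2(\R,dx)$. Without $\cX$ it equals $\overline{S(f_x)}$, where $f_x(v)=\chi(v/\eta)\overline{a_1(-x-v)}$. Thus, up to negligible terms,
\[
|H(a_1,b)|^2\ll\int_\R\int_0^{3\eta}|S(f_x)\,\cM(b(\cdot+y))|^2\,dy\,dx .
\]
The function $f_x$ is supported in $(-\infty,8\eta]$, satisfies $\int|f_x'|^2\ll1/\eta$, and vanishes unless $x$ lies in an interval of length $O(\eta)$. By (\ref{pieri}) and Theorem \ref{orth}, the integrand has mean $O(1/\eta)$. The domain has area $O(\eta^2)$, and the lemma follows.
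\end{proof}

\begin{thm}\label{main}
With probability tending to $1$, no $L_i(0)$ vanishes. The functions $L_i(z)/L_i(0)$, $1\le i\le r$, converge jointly in law to independent copies of $\xi$.
\end{thm}

\begin{proof}
Let $\chi_T\in\cG$ equal $1$ on $[0,T]$, with $\chi_T$ and $\chi_T'$ bounded independently of $T$. For $\alpha\in\mathbb C$ and $\re\gamma>0$, take $a=\chi_2e^{-\alpha v}$ and $b=\chi_Te^{-\gamma v}$ in (\ref{pieri}). This gives
\[
S(a)\cM(b)=1+(\gamma-\alpha)H(a,b)+H(\chi_2'e^{-\alpha v},b)-H(a,\chi_T'e^{-\gamma v}).
\]
Let $a^\eta$ be $a$ cut off smoothly between $1-2\eta$ and $1-\eta$. By (\ref{afe}) and Lemma \ref{edge},
\begin{equation}\label{approx}
\E'\big|L(\alpha)\cM(b)-1-(\gamma-\alpha)H(a^\eta,b)\big|^2\ll\eta+e^{-2T\re\gamma}+o(1),
\end{equation}
locally uniformly in $\alpha$. Thus $L(\alpha)\cM(b)$ is bounded in mean square, and $L(\gamma)\cM(b)$ is close to $1$ with high probability.

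Two things follow. First, by Cauchy's estimates and Montel's theorem, the random functions $L_i(z)/L_i(1)$ are tight. Let $(Z_i)$ be a subsequential limit in law. As $L_i(1)/L_i(\gamma)$ is also tight, $Z_i(\gamma)\ne0$ almost surely for each $\gamma$ with $\re\gamma>0$. Secondly, for $\alpha\ne\gamma$,
\[
h(L;\alpha,\gamma):=\frac{L(\alpha)/L(\gamma)-1}{\gamma-\alpha}
\]
is approximated in probability by $H(a^\eta,b)$, when $m\to\infty$ and then $\eta\to0$, $T\to\infty$.

We compare this with the unitary group. With $x=e^{-\gamma/N}$ and $y=e^{-\alpha/N}$, Pieri's rule gives
\[
\frac{\det(1-yU)}{\det(1-xU)}=1+(x-y)\sum_{u\ge0}\ \sum_{0\le v<N}x^u(-y)^vs_{(u+1,1^v)}(U).
\]
By Giambelli's formula [Ma], the minors of the matrix $(s_{(u+1,1^v)})$ are distinct irreducible characters, hence orthonormal. Apply the Cauchy-Binet formula and let $N\to\infty$. For $\re\alpha<0<\re\gamma$ the ratios have bounded moments of every order [C-N-N]. We find that the minors of $h(\xi;\alpha_s,\gamma_t)$ satisfy the relations of Theorem \ref{orth} exactly, with $a_s={\bf 1}_{[0,1]}e^{-\alpha_sv}$ and $b_t=e^{-\gamma_tv}$.

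Let $\xi_1,\dots,\xi_r$ be independent copies of $\xi$. Let $\mathcal R$ be any linear combination of products, over $i$, of such minors. Theorem \ref{orth} and Fatou's lemma now give
\begin{equation}\label{ineq}
\E|\mathcal R(Z_1,\dots,Z_r)|^2\le\E|\mathcal R(\xi_1,\dots,\xi_r)|^2 .
\end{equation}

The functional equation turns this inequality into an equality of laws. Put
\[
J(f;\gamma)=e^{-\re\gamma}f(-\bar\gamma)/f(\gamma).
\]
This has modulus one for $f=\xi_i$, and also for $f=Z_i$ by (\ref{Xlim}). The identity
\[
\det\Big(\frac1{\gamma_t-\alpha_s}+h(f;\alpha_s,\gamma_t)\Big)=\det\Big(\frac1{\gamma_t-\alpha_s}\Big)\prod_s\frac{f(\alpha_s)}{f(\gamma_s)}
\]
shows that every monomial $\prod_{i,s}J(f_i;\gamma_{is})$ with distinct $\gamma_{is}$ is one of the expressions $\mathcal R$. Apply (\ref{ineq}) to $J_1+uJ_2$, where $J_1,J_2$ are such monomials and $|u|=1$. The squared terms cancel, and since $u$ is arbitrary, $\E(J_1\overline{J_2})$ is the same for $(Z_i)$ and $(\xi_i)$. Repeated $\gamma_{is}$ are included by bounded convergence.

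Let $\gamma$ run over a countable dense subset of the right half-plane. The variables $J(Z_i;\gamma)$ then have the same Fourier coefficients as the $J(\xi_i;\gamma)$, hence the same joint law. These values determine an entire function up to a scalar. Indeed, the quotient $f$ of two functions with the same values satisfies $f(\gamma)=f(-\bar\gamma)$, so it is both meromorphic and anti-meromorphic. An injective Borel map between standard Borel spaces has a Borel inverse. So $(Z_i)$ has the law of $(\xi_i/\xi_i(1))$. This identifies every subsequential limit. Since $\xi(0)=1$, we may divide by the values at $0$.
\end{proof}

\begin{cor}\label{critical}
Fix $T>0$. With probability tending to $1$, each $L(s,\sigma\times\pi_i)$ has $(1+o(1))Tn_i\log q/\pi$ non-trivial zeros with $|\im s|\le T$. All but $o(\log q)$ of them are simple, lie on $\re s=\frac12$, and are not zeros of any $L(s,\sigma\times\pi_{i'})$ with $i'\ne i$.
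\end{cor}

\begin{proof}
Fix $i$, and call a zero good if it has the three stated properties. For real $t$ apply Theorem \ref{main} to the twists $\pi_{i'}|\det|^{it}$. The zeros of $\xi$ are simple, and those of $L$ are symmetric about the critical line. By Hurwitz's theorem, the single zero of $L$ near a zero of $\xi$ is its own reflection. Independent sine processes, however scaled, are almost surely disjoint. So the number $N(t)$ of good zeros with ordinate in $[t,t+2\pi/\ell]$ converges in law to the number of points of the sine process in $[0,1]$, which has mean $1$.

For all but finitely many values of $t-t'$, the theorem applies to the $2r$ twists at once and shows that $N(t)$ and $N(t')$ are asymptotically independent. For a fixed interval $I$ and bound $B$, the variance of $\int_I\min(N(t),B)\,dt$ therefore tends to zero. Let $B\to\infty$. In probability, $I$ contains at least $(1-o(1))|I|\ell/2\pi$ ordinates of good zeros.

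On $\cF_m'$ the Hadamard product gives, with $\varrho$ running over the non-trivial zeros,
\[
\sum_\varrho\re\frac1{3-\varrho}=\frac\ell2+o(\ell)=\frac\ell{2\pi}\int_\R\re\frac{1}{5/2-it}\,dt+o(\ell).
\]
All terms are positive, and a zero of height at most $T$ contributes $\gg_T1$. The good zeros just counted already account for the right hand side. There is room for only $o(\ell)$ further zeros of height at most $T$.
\end{proof}

\begin{rmk}
{\rm These results are statistical and need $m\to\infty$. They give no new zero-free region for a prescribed $L$-function, and no limit law in fixed degree. The rate of convergence is ineffective, because the constant in (T) is. Some input of that kind is to be expected, since an exceptional zero distorts the spacing of the critical zeros of other $L$-functions [C-I].}
\end{rmk}

\begin{center}{\sc References}\end{center}
{\small\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

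[A-F] L. Alp\"oge and R. Furman. More than two thirds of the zeta zeros are simple and on the critical line. arXiv:2608.13637.

[B-C-L] S. Baluyot, V. Chandee and X. Li. Low-lying zeros of a large orthogonal family of automorphic $L$-functions. Preprint, 2023.

[Ban] W. Banaszczyk. New bounds in some transference theorems in the geometry of numbers. {\it Math. Ann.} {\bf 296} (1993).

[Bar] E.M. Baruch. A proof of Kirillov's conjecture. {\it Ann. of Math.} {\bf 158} (2003).

[Be] J. Bernstein. $P$-invariant distributions on ${\rm GL}(N)$ and the classification of unitary representations of ${\rm GL}(N)$. Lecture Notes in Math. 1041, Springer, 1984.

[BP-C-Z] R. Beuzart-Plessis, P.-H. Chaudouard and M. Zydor. The global Gan-Gross-Prasad conjecture for unitary groups: the endoscopic case. {\it Publ. Math. IH\'ES} {\bf 135} (2022).

[Bl] V. Blomer. Density theorems for ${\rm GL}(n)$. {\it Invent. Math.} {\bf 232} (2023).

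[B-O-S] A. Borodin, G. Olshanski and E. Strahov. Giambelli compatible point processes. {\it Adv. in Appl. Math.} {\bf 37} (2006).

[Br1] F. Brumley. Effective multiplicity one on ${\rm GL}_n$ and narrow zero-free regions for Rankin-Selberg $L$-functions. {\it Amer. J. Math.} {\bf 128} (2006).

[Br2] F. Brumley. Appendix to E. Lapid, On the Harish-Chandra Schwartz space of $G(F)\bs G(\A)$. {\it Automorphic representations and $L$-functions}, Tata Institute, 2013.

[B-T-Z] F. Brumley, J. Thorner and A. Zaman. Zeros of Rankin-Selberg $L$-functions at the edge of the critical strip. {\it J. Eur. Math. Soc.} {\bf 24} (2022).

[B-G] D. Bump and A. Gamburd. On the averages of characteristic polynomials from classical groups. {\it Comm. Math. Phys.} {\bf 265} (2006).

[B-H] C.J. Bushnell and G. Henniart. An upper bound on conductors for pairs. {\it J. Number Theory} {\bf 65} (1997).

[C-L] V. Chandee and Y. Lee. $n$-level density of the low-lying zeros of primitive Dirichlet $L$-functions. {\it Adv. Math.} {\bf 369} (2020).

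[C-N-N] R. Chhaibi, J. Najnudel and A. Nikeghbali. The circular unitary ensemble and the Riemann zeta function: the microscopic landscape and a new approach to ratios. {\it Invent. Math.} {\bf 207} (2017).

[C-I] J.B. Conrey and H. Iwaniec. Spacing of zeros of Hecke $L$-functions and the class number problem. {\it Acta Arith.} {\bf 103} (2002).

[C-K-L-T] J.B. Conrey, C.-H. Kwan, Y. Lin and C.L. Turnage-Butterbaugh. Critical zeros and unconditional mean value theorems for twisted PGL(2) and PGL(3) $L$-functions. arXiv:2607.00282.

[F-L-O] B. Feigon, E. Lapid and O. Offen. On representations distinguished by unitary groups. {\it Publ. Math. IH\'ES} {\bf 115} (2012).

[G-L-S-S] D. Goldston, J. Lee, J. Schettler and A.I. Suriajaya. Pair correlation conjecture for the zeros of the Riemann zeta-function I: simple and critical zeros. arXiv:2503.15449.

[Gr] D. Grayson. Reduction theory using semistability. {\it Comment. Math. Helv.} {\bf 59} (1984).

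[H] S. Helgason. {\it Groups and geometric analysis.} Academic Press, 1984.

[I-L-S] H. Iwaniec, W. Luo and P. Sarnak. Low lying zeros of families of $L$-functions. {\it Publ. Math. IH\'ES} {\bf 91} (2000).

[J-PS-S] H. Jacquet, I.I. Piatetski-Shapiro and J. Shalika. Rankin-Selberg convolutions. {\it Amer. J. Math.} {\bf 105} (1983).

[J] Y. Jiang. On Hypothesis H of Rudnick and Sarnak. arXiv:2507.20653.

[K-S] N. Katz and P. Sarnak. {\it Random matrices, Frobenius eigenvalues, and monodromy.} Amer. Math. Soc., 1999.

[K-L] A. Knightly and C. Li. Simple supercuspidal representations of ${\rm GL}(n)$. {\it Taiwanese J. Math.} {\bf 19} (2015).

[L-R-S] W. Luo, Z. Rudnick and P. Sarnak. On the generalized Ramanujan conjecture for ${\rm GL}(n)$. {\it Proc. Sympos. Pure Math.} {\bf 66}, Part 2 (1999).

[Ma] I.G. Macdonald. {\it Symmetric functions and Hall polynomials.} Second edition, Oxford, 1995.

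[Mi] M. Miyauchi. Whittaker functions associated to newforms for ${\rm GL}(n)$ over $p$-adic fields. {\it J. Math. Soc. Japan} {\bf 66} (2014).

[M-Y] M. Miyauchi and T. Yamauchi. A remark on conductor, depth and principal congruence subgroups. {\it J. Algebra} {\bf 592} (2022).

[Mo] H.L. Montgomery. The pair correlation of zeros of the zeta function. {\it Proc. Sympos. Pure Math.} {\bf 24} (1973).

[M-S] W. M\"uller and B. Speh. Absolute convergence of the spectral side of the Arthur trace formula for ${\rm GL}_n$. {\it Geom. Funct. Anal.} {\bf 14} (2004).

[R-S] Z. Rudnick and P. Sarnak. Zeros of principal $L$-functions and random matrix theory. {\it Duke Math. J.} {\bf 81} (1996).

[S-V] Y. Sakellaridis and A. Venkatesh. Periods and harmonic analysis on spherical varieties. {\it Ast\'erisque} {\bf 396} (2017).

[Sh] T. Shintani. On an explicit formula for class-1 ``Whittaker functions'' on ${\rm GL}_n$ over $\mathfrak P$-adic fields. {\it Proc. Japan Acad.} {\bf 52} (1976).

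[S-T] K. Soundararajan and J. Thorner. Weak subconvexity without a Ramanujan hypothesis. With an appendix by F. Brumley. {\it Duke Math. J.} {\bf 168} (2019).

[T] J. Thorner. Power sums and Siegel-type zero-free regions for $L$-functions. arXiv:2608.12257.
\par}

\end{document}
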